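# Tidal Capture for the Two Body Euler–Poisson System

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two point masses that arrive from infinity separate again. Two stars need not, because each raises a tide on the other. We prove this for the free boundary Euler–Poisson system with $4/3<\gamma<2$ and arbitrary masses. For every sufficiently distant parabolic or hyperbolic orbit of bounded eccentricity, we construct a classical solution that starts at $t=-\infty$ as two Lane–Emden stars, and we follow it for an exponentially long time after the encounter. The encounter is always inelastic: the orbit loses a positive amount of energy, exponentially small in the $3/2$ power of the pericentre distance. Parabolic and slightly hyperbolic orbits become elliptic, and the stars then fall back along every continuation in which they stay well separated and the total energy does not increase. When the quadrupole mode is the slowest oscillation, we show that the Press–Teukolsky formula for the energy loss is asymptotically exact.

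## 1 Introduction

A self-gravitating polytropic gas with density $\rho$ and velocity $u$ obeys the Euler–Poisson system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_t+u\cdot\nabla)u+\nabla\rho^\gamma+\rho\nabla\phi=0,\qquad \phi=-|x|^{-1}*\rho. \tag{1.1}$$
Throughout, $4/3<\gamma<2$. For each mass there is then a radial, compactly supported equilibrium, the Lane–Emden star. It minimises the energy at fixed mass [Re]. Its linear theory is developed in [Li, JMak, LZ], and its conditional nonlinear stability in [Re, LWZ].

The surface of a Lane–Emden star is a *physical vacuum* boundary: $\rho^{\gamma-1}$ vanishes there with nonzero normal derivative. The local theory of such boundaries is due to Coutand and Shkoller [CS] and Jang and Masmoudi [JMas]; see also [GL, IT]. Hadžić and Jang [HJ] constructed global expanding solutions of (1.1) in this class.

### 1.1 The Euler–Poisson System for Two Stars

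We study solutions $\rho=\rho_1+\rho_2$ whose components have disjoint supports. Each is bounded by a physical vacuum boundary that moves with the gas.

Parmeshwar [Pa] constructed global solutions with $N$ components, all of small density, expanding and receding from each other. Uniformly rotating binaries were found by McCann [Mc]; see also [JS]. For the gravitational Hartree equation, solitary waves following unbounded Newtonian orbits in one time direction were constructed in [KMR, Wu]. None of these results describes the outcome of an encounter.

Fabian, Pringle and Rees [FPR] proposed that an encounter can turn two unbound stars into a binary, by transferring orbital energy to stellar oscillations. This is called *tidal capture*. Press and Teukolsky [PT] computed the transfer in the linear approximation; see also [La].

The closest rigorous work is that of Miao and Shahshahani [MS], which builds on a linear analysis by Christodoulou. They follow two incompressible bodies up to their first closest approach, at a large distance $D$. At that moment the tidal energy has size $D^{-6}$ and can exceed the incoming energy. They point out that capture would follow if enough of it were retained as the bodies recede, and they leave this open.

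We determine what happens after the closest approach for gaseous stars. The retained energy is smaller than every power of $D$, but it is never zero.

**Theorem 1.1 (Main result: informal statement).** *Two Lane–Emden stars that arrive from infinity on an orbit of bounded eccentricity and large pericentre distance $D$ lose orbital energy $\Delta E$, where*
$$e^{-CD^{3/2}}\le\Delta E\le e^{-cD^{3/2}}.$$
*If the incoming energy is at most $\Delta E/2$, they leave on an ellipse.*

This is an analogue for stars of the inelasticity of soliton collisions [MM]. As in the theory of exponentially small splitting of separatrices [Lz, GGSZ], we compare an incoming and an outgoing solution near a complex singularity of the unperturbed orbit. Three additional ideas make this possible for a quasilinear free boundary problem.

1. In Lagrangian coordinates, the irrotational equations are elliptic along curves in the complex time plane that are transversal to the real direction. We solve them by contraction, with no loss of derivatives.
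2. Near the complex singularity the tidal field is not small. A rotation of the orbit through a large imaginary angle makes it small.
3. The same ellipticity, used in a very thin lens, continues the solution until the tide is weaker than the oscillation it has left behind.

Sections 2 and 3 set up the equations and spaces, and Section 4 states the results. Section 5 estimates the forces. Section 6 constructs the incoming and outgoing solutions, and Section 7 measures their difference. Sections 8 and 9 prove the theorems. The appendices contain weighted estimates and facts about a single star.

## 2 Lagrangian Formulation

Fix masses $M_1,M_2>0$ and put
$$\mu=M_1+M_2,\qquad M_r=M_1M_2/\mu,\qquad \alpha=1/(\gamma-1)\in(1,3).$$
Let $\bar\rho_\kappa$ be the Lane–Emden density of mass $M_\kappa$, supported in the ball $B_\kappa$ of radius $R_\kappa$. Its enthalpy is $w_\kappa=(1+\alpha)\bar\rho_\kappa^{1/\alpha}$. We omit $\kappa$ for a single star and for the pair.

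Write the flow maps as
$$\eta_\kappa=X_\kappa(t)+\zeta_\kappa,\qquad \zeta_\kappa=x+\theta_\kappa(t,x),\qquad \int\bar\rho_\kappa\theta_\kappa\,dx=0.$$
Here $\rho_\kappa$ is the push-forward of $\bar\rho_\kappa$ by $\eta_\kappa$, and $M_1X_1+M_2X_2=0$. Let $X=X_1-X_2$, $J=\det\nabla\zeta$ and $\mathsf K(z)=z(z\cdot z)^{-3/2}$. Then (1.1) becomes
$$\theta''=\mathcal F(\theta)+\mathcal T(X,\theta),\qquad X''=-\mu\mathsf K(X)+f(X,\theta). \tag{2.1}$$
The pressure and self-interaction terms are
$$\mathcal F(\theta)=-(\nabla\zeta)^{-\top}\nabla(wJ^{-1/\alpha})-G,\qquad G(x)=\int\bar\rho(x')\,\mathsf K(\zeta(x)-\zeta(x'))\,dx'.$$
Let $\langle\cdot\rangle$ denote the $\bar\rho_1$-average. The tidal terms are
$$\mathcal T_1=\langle I_1\rangle-I_1,\qquad f=\mu\mathsf K(X)-\frac{\mu}{M_2}\langle I_1\rangle,\qquad I_1(x)=\int\bar\rho_2(x')\,\mathsf K(X+\zeta_1(x)-\zeta_2(x'))\,dx',$$
and $\mathcal T_2$ is defined symmetrically.

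Let $\mathcal E_\kappa\ge0$ be the excess of $\int\alpha\rho_\kappa^\gamma-\frac12\iint\rho_\kappa(x)\rho_\kappa(x')|x-x'|^{-1}$ over its value at $\bar\rho_\kappa$. Let $\mathcal U=-\iint\rho_1(x)\rho_2(x')|x-x'|^{-1}$. The energy and angular momentum
$$\tfrac12M_r|X'|^2+\mathcal U+\sum_\kappa\Big(\tfrac12\int\bar\rho_\kappa|\theta_\kappa'|^2+\mathcal E_\kappa\Big),\qquad M_rX\times X'+\sum_\kappa\int\bar\rho_\kappa\,\zeta_\kappa\times\theta_\kappa' \tag{2.2}$$
are conserved. The *orbital energy* is
$$E_{\rm orb}=\tfrac12M_r|X'|^2-\frac{M_1M_2}{|X|}.$$

## 3 Notation

### 3.1 Function Spaces

Let $d$ be a smooth positive radial function in $B$, equal to $R-|x|$ near $\partial B$. Let $\Gamma$ denote any of the fields $x_i\partial_j-x_j\partial_i$. Put
$$\|F\|_{H^k_\beta}^2=\sum_{j\le k}\int_Bd^\beta|\nabla^jF|^2,\qquad L^2_\beta=H^0_\beta,\qquad \mathcal H^{n,i}=H^{n+i}_{\alpha+2i}.$$
A tilde over a space means that $F$, $\Gamma F$ and $\Gamma^2F$ all belong to it. Our two main spaces of complex vector fields are
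$$\mathcal X^0=\widetilde{\mathcal H}^{2,2},\qquad \mathcal X^1=\widetilde{\mathcal H}^{3,3},$$
with norms $\|\cdot\|_0$ and $\|\cdot\|_1$. The norm of $L^2(\bar\rho\,dx)$ is $\|\cdot\|$.

By Lemma A.1, every $\theta\in\mathcal X^1$ is $C^1$ up to the boundary, and $d\,\nabla^2\theta\to0$ there. Small real solutions of (2.1) in $\mathcal X^1$ are therefore classical and satisfy the physical vacuum condition.

### 3.2 Oscillation Modes

Let $P$ be the orthogonal projection of $L^2(\bar\rho\,dx)$ onto gradients, and let $Q=1-P$. The linearisation of $-\mathcal F$ at $0$ is
$$L\theta=\nabla\mathcal D\theta-4\pi\mathbb T(\bar\rho\theta),\qquad \mathcal D\theta=-\tfrac1\alpha w\operatorname{div}\theta-\nabla w\cdot\theta,\qquad \mathbb T=\nabla\Delta^{-1}\operatorname{div}.$$
It vanishes on the range of $Q$.

By Proposition 5.1 and Lemma B.1, the gradient fields of mean zero have an orthonormal basis $e_j=\nabla(u_j(|x|)Y_{l_j}^{m_j})$ with $Le_j=\omega_j^2e_j$ and $\omega_j>0$. On this space put
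$$\Omega=L^{1/2},\qquad \|z\|_{(n)}^2=\sum_j(1+l_j)^4\omega_j^{2n}|z_j|^2.$$

Taking both stars together, let $\omega_0$ be the least frequency, and $\omega_f\ge\omega_0$ the least frequency with $l=2$. Let $e^\kappa$ be the lowest mode of star $\kappa$ with $l=m=2$, its *f-mode*. By Lemma B.1,
$$q_\kappa:=\Big|\int\bar\rho_\kappa\,\nabla(x_1+ix_2)^2\cdot\overline{e^\kappa}\,dx\Big|>0.$$

### 3.3 Kepler Orbits

Let $X_K$ be the solution of $X''=-\mu\mathsf K(X)$ with eccentricity $\mathsf e\in[1,\mathsf e_{\max}]$ that moves anticlockwise in the plane $x_3=0$ and has pericentre $X_K(0)=(D,0,0)$. Its energy is $E=M_1M_2(\mathsf e-1)/2D$. Put
$$T=D^{3/2},\qquad t_*=\frac{T}{\sqrt\mu}\,\frac{\sqrt{\mathsf e^2-1}-\arccos(1/\mathsf e)}{(\mathsf e-1)^{3/2}},$$
where the last fraction equals $2\sqrt2/3$ at $\mathsf e=1$.

Constants may depend on $\gamma$, $M_\kappa$, $\mathsf e_{\max}$ and a small fixed $\delta>0$. The symbol $o(1)$ refers to $D\to\infty$, uniformly in $\mathsf e$.

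## 4 Main Results

**Theorem 4.1 (Inelasticity of tidal encounters).** *There are $D_0$ and $C$ such that for every Kepler orbit as above with $D\ge D_0$ the following holds. There is a number $\Delta E$ with*
$$D^{-C}e^{-2\omega_ft_*}\le\Delta E\le e^{-2(1-3\delta)\omega_0t_*}, \tag{4.1}$$
*and an irrotational classical solution of (2.1) on $(-\infty,T_2]$, where $T_2=\Delta E^{-3/10}$. It is real analytic in $t$, satisfies $\|\theta(t)\|_1\le CD^{-3}$, and has these properties.*

1. *As $t\to-\infty$ we have $X-X_K\to0$ and $E_{\rm orb}\to E$. Moreover $\rho_\kappa(t,X_\kappa+\cdot)\to\bar\rho_\kappa$ and $u_\kappa-X_\kappa'\to0$ uniformly.*
2. *Uniformly for $\Delta E^{-2/7}\le t\le T_2$,*
$$E_{\rm orb}(t)=E-(1+o(1))\,\Delta E. \tag{4.2}$$
3. *If $\omega_0=\omega_f$, then*
$$\Delta E=(1+o(1))\,\frac\pi4\,\frac{(1+\mathsf e)^{3/2}}{\mathsf e^4\mu^{5/2}}\;\omega_f^3\,D^{3/2}e^{-2\omega_ft_*}\sum_\kappa M_{3-\kappa}^2\,q_\kappa^2, \tag{4.3}$$
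*where the sum is over the stars whose f-mode has frequency $\omega_f$.*

Formula (4.3) is the leading term of the linear prediction of [PT]. Its hypothesis holds for $\gamma$ near $2$, by Remark B.2. Numerical frequencies [Co] indicate that it also holds for $\gamma=5/3$, but we do not prove this. The rest of the theorem needs no such hypothesis.

The oscillations might eventually form shocks. We therefore describe the later motion in a class that requires no regularity.

**Definition 4.2.** An *admissible continuation* on $[T_2,T_3)$ consists of densities $\rho_\kappa\ge0$ of mass $M_\kappa$, with velocities $u_\kappa$, potentials $\phi_\kappa$ and centres of mass $X_\kappa$, such that:

- $M_\kappa X_\kappa'=\int\rho_\kappa u_\kappa$ and $M_\kappa X_\kappa''=-\int\rho_\kappa\nabla\phi_{3-\kappa}$, with $X_\kappa$ and $X_\kappa'$ continuous at $T_2$;
- the total energy does not exceed its value at $T_2$;
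- $\operatorname{supp}\rho_\kappa\subset B(X_\kappa,|X|/8)$.

The first condition follows from the balance of mass and momentum, in classical or weak form.

**Theorem 4.3 (Tidal capture).** *In Theorem 4.1 suppose that $E\le\Delta E/2$. This holds whenever $0\le E\le\frac12D^{-C}e^{-2\omega_ft_*}$. Then, along any admissible continuation, (4.2) holds and $|X|$ is concave until $|X|$ returns to the value $|X(T_2)|$. If $T_3\ge C\Delta E^{-3/2}$, the return takes place, after $|X|$ has reached the maximum*
$$(1+o(1))\,\frac{M_1M_2}{\Delta E-E}.$$

**Remark 4.4.** The change of sign of the orbital energy in Theorem 4.1 is unconditional. Theorem 4.3 applies to every admissible continuation, but we do not prove that one exists up to the return. We also make no claim about later passages, or about uniqueness of the incoming solution outside the class of Section 6.

## 5 Estimates for the Pressure and the Gravitational Potential

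### 5.1 Self Interaction Terms

**Proposition 5.1.**

1. *$P$ is bounded on $\mathcal X^0$ and $\mathcal X^1$. On gradients, $L$ is self-adjoint with compact resolvent. On gradients of mean zero, $\|\cdot\|_0\asymp\|\cdot\|_{(4)}$ and $\|\cdot\|_1\asymp\|\cdot\|_{(6)}$.*
2. *$\mathcal F$ extends holomorphically from a ball of $\mathcal X^1$ into $\mathcal X^0$. We have $\mathcal F(\theta)=-L\theta+N(\theta)$ with $\|N(\theta)\|_0\lesssim\|\theta\|_1^2$.*
3. *The bilinear map $\mathcal B(\theta,v)=Q(\nabla\theta^\top v)$ is bounded from $\mathcal X^1\times\mathcal X^1$ to $\mathcal X^1$.*

*Proof.* The linear operators below commute with rotations, so their bounds pass to the spaces with a tilde.

(1) By Lemma A.1, $\mathcal D$ maps $\mathcal H^{k,k}$ to $\mathcal H^{k,k-1}$ for $1\le k\le3$. Since $P\theta=\nabla\psi$ with $\mathcal D\nabla\psi=\mathcal D\theta$, Lemma A.3 bounds $P$.

Put $\bar\rho_h=\alpha\bar\rho/w$. Then $\mathcal D\nabla=-\bar\rho_h^{-1}\operatorname{div}(\bar\rho\nabla\,\cdot\,)$ is the self-adjoint operator in $L^2(\bar\rho_h\,dx)$ with form $\int\bar\rho|\nabla\psi|^2$ on $H^1_\alpha$. No boundary condition arises, because $C_c^\infty(B)$ is dense in $H^1_\alpha$ for $\alpha>1$. The resolvent is compact by (A.1).

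Hence $L_0=\nabla\mathcal D$ is self-adjoint on gradients, with compact resolvent and domain $\{\mathcal D\theta\in H^1_\alpha\}$. By Lemma A.3 and induction, $\operatorname{Dom}L_0^k$ consists of the gradients in $\mathcal H^{k,k}$, for $k\le3$. By Lemmas A.1 and A.2, the symmetric operator $\theta\mapsto\mathbb T(\bar\rho\theta)$ is bounded on $\mathcal H^{k,k}$ for $k\le2$. Thus $\operatorname{Dom}L^k=\operatorname{Dom}L_0^k$ for $k\le3$. With Lemma B.1 this gives the equivalence of norms.

(2) We have $\nabla\theta\in\widetilde{\mathcal H}^{2,3}\subset\mathcal X^0$, and both spaces are algebras. The map $F\mapsto\nabla(wF)$ is bounded from the first to the second. So the pressure term is holomorphic.

For $G$, fix $\beta$ with $\max(0,\alpha-2)<\beta<1$. Let $\mathcal Z$ be the space of functions on $2B$ that lie in $\widetilde H^3_{\beta+4}$ on each side of $\partial B$, where $d$ now measures the distance to $\partial B$ on both sides. By Lemma A.1, $\mathcal Z$ is an algebra, and it contains $\bar\rho$.

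We claim that $\mathbb T$ is bounded on fields in $\mathcal Z$ supported in $\frac32B$. For such a field $F$, (A.1) gives $\Gamma^jF\in L^2_\beta$ for $j\le3$. The weight $\min(1,d)^\beta$ belongs to the class $A_2$, and Riesz transforms are bounded on $L^2$ with such weights [St, Ch. V]. So $\Gamma^j\mathbb TF\in L^2_\beta$ for $j\le3$. Lemma A.2 with $n=1$, $i=2$ proves the claim.

Extend $\theta$ by even reflection in $\partial B$ and a cutoff supported in $\frac32B$. Then $\nabla\theta\in\mathcal Z$. Let $A=(\nabla\zeta)^{-1}$, with columns $A_i$. For real $\theta$, pulling back $\Delta\partial_i\phi=4\pi\partial_i\rho$ by $\zeta$ gives
$$\nabla G_i=\mathbb T\big(4\pi\bar\rho A_i-(JAA^\top-1)\nabla G_i\big).$$
The Neumann series for this equation converges in $L^2$ and in $\mathcal Z$, and is holomorphic in $\theta$. The identity $\int\bar\rho G=0$ fixes the constant of integration. Hence $G$ is holomorphic with values in $\widetilde H^4_{\beta+4}\subset\mathcal X^0$.

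(3) Let $F=\nabla\theta^\top v$. Then $\operatorname{curl}F=\sum_j\nabla v^j\times\nabla\theta^j\in\widetilde H^5_{\alpha+6}$. For a radial $\chi\in C_c^\infty(\frac14B)$ of integral one, put
$$\mathcal RU(x)=\int\chi(y)\int_0^1\tau\,U(y+\tau(x-y))\times(x-y)\,d\tau\,dy.$$
By [CM], $\operatorname{curl}\mathcal RU=U$ if $\operatorname{div}U=0$, and $\mathcal R$ is bounded from $H^5$ to $H^6$ on each ball $\{|x|<r\}$ with $R/2\le r\le R$. The bound is uniform in $r$, because these balls have uniformly bounded extension operators.

Integrating the squared bound against $(R-r)^{\alpha+5}dr$ shows that $\mathcal R:H^5_{\alpha+6}\to H^6_{\alpha+6}$. Since $F-\mathcal R\operatorname{curl}F$ is a gradient, $QF=Q\mathcal R\operatorname{curl}F\in\mathcal X^1$. ∎

### 5.2 Tidal Terms

**Lemma 5.2.** *Let $X_0\in\mathbb C^3$, choose a square root $r$ of $X_0\cdot X_0$, and suppose that $\ell=|r|^2/|X_0|$ is large. Put $\hat\varepsilon=|r|^{-1}\ell^{-2}$. For $|X-X_0|\le1$ and $\theta$ in a small ball of $\mathcal X^1$, the maps $\mathcal T$ and $f$ are holomorphic, $f(X,0)=0$, and for $i,j\ge0$*
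$$|\nabla^{1+i}\mathsf K(X)|+\|\partial_X^i\partial_\theta^j\mathcal T\|_0+\ell\,|\partial_X^i\partial_\theta^jf|\lesssim\hat\varepsilon\,\ell^{-i}.$$

*Proof.* For $|z|\le\ell/4$ we have $|(X_0+z)\cdot(X_0+z)-r^2|\le\frac9{16}|r|^2$. The Newtonian potential is therefore holomorphic and $O(|r|^{-1})$ on this ball, so $|\nabla^n\mathsf K(X)|\le C^{n+1}n!\,|r|^{-1}\ell^{-1-n}$.

The Taylor series of $\mathsf K$ at $X$, evaluated at $\zeta_1-\zeta_2(x')$, thus converges in the algebra $\mathcal X^0$. Its constant term drops out of $\mathcal T$. Its constant and linear terms drop out of $f$, since $\zeta_\kappa$ has mean zero. Finally, $f(X,0)=0$ by the mean value property of harmonic polynomials. ∎

### 5.3 The Irrotational System

Write $\theta=y+b$ with $y=P\theta$ and $b=Q\theta$, and put $z^\pm=\Omega y\pm iy'$. We shall solve
$$\begin{aligned}(z^\pm)'&=\mp i\Omega z^\pm\pm ig,& g&=P\big(N(\theta)+\mathcal T(X,\theta)\big),\\ b'&=-\mathcal B(\theta,\theta'),& X''&=-\mu\mathsf K(X)+f(X,\theta).\end{aligned} \tag{5.1}$$

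Small real solutions of (5.1) are irrotational solutions of (2.1). Indeed, the equation for $b$ says that $\nabla\zeta^\top\theta'$ is a gradient, so the flow is irrotational. Differentiating in $t$ shows that $\nabla\zeta^\top\theta''$ is a gradient. So are $\nabla\zeta^\top\mathcal F$ and $\nabla\zeta^\top\mathcal T$. The residual $\mathsf R=\theta''-\mathcal F-\mathcal T$ therefore satisfies
$$P\mathsf R=0,\qquad Q\mathsf R=-Q(\nabla\theta^\top\mathsf R). \tag{5.2}$$
Since $\|\nabla\theta\|_{L^\infty}<1$, it vanishes.

From now on all fields are symmetric under reflection in the plane $x_3=0$, and $X$ lies in that plane. We use the coordinates $X_\pm=X^1\pm iX^2$. For $\Lambda\in\mathbb C\setminus\{0\}$, let $R_\Lambda$ be the complex rotation $X_\pm\mapsto\Lambda^{\pm1}X_\pm$. It preserves $X\cdot X$ and commutes with $\mathsf K$.

## 6 Incoming and Outgoing Solutions

### 6.1 The Kepler Orbit in Complex Time

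Write $Z_\pm=(X_K)_\pm$ and $r^2=Z_+Z_-$, and put
$$s=|t-it_*|,\qquad \nu=\min(1,s/T)^{1/2}.$$
For a small fixed $c>0$ define the sectors
$$S(a_+,a_-)=\{-a_-+c\operatorname{Re}t<\operatorname{Im}t<a_+-c\operatorname{Re}t\},$$
$$S_0=S\big((1-\delta)t_*,(1-\delta)t_*\big),\qquad S_1=S\big(t_*-1,(1-\delta)t_*+1\big).$$

**Lemma 6.1.** *The functions $Z_\pm$ and $r$ extend holomorphically, without zeros, to the plane slit along $\{i\sigma:|\sigma|\ge t_*\}$. If $c$ is small and $C_1$ is large, the following hold in $S_1$, and symmetrically in its mirror image in the imaginary axis.*

1. *For $\operatorname{Re}t\ge-C_1T$ we have $|Z_+|\asymp D\nu^2$, $|Z_-|\asymp D$ and $|Z_+'|+\nu|Z_-'|\lesssim D/T$.*
2. *For $\operatorname{Re}t\le-C_1T$ we have $|Z_\pm|\asymp|r|\gtrsim|t|^{2/3}$ and $|Z_\pm'|\lesssim|r|/|t|$. The operator norm of $\mu\nabla\mathsf K(X_K)$ is at most $\frac12(\operatorname{Re}t)^{-2}$.*
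3. *Let $Z_*=2D(1+\mathsf e)/\mathsf e$ and $\mathsf h=\sqrt{\mu D(1+\mathsf e)}$. For $s\le T$,*
$$Z_-=Z_*(1+O(\nu)),\qquad r^2=2i\mathsf h\,(t-it_*)(1+O(\nu)).$$

*Proof.* By scaling take $D=\mu=1$. In Levi-Civita's variable $u$,
$$Z_\pm=\Big(\cosh\lambda u\pm\frac{i\sqrt{1+\mathsf e}}{2\lambda}\sinh\lambda u\Big)^2,\qquad \frac{dt}{du}=r=\frac{\mathsf e\cosh2\lambda u-1}{\mathsf e-1},\qquad \lambda^2=\frac{\mathsf e-1}4.$$
These are entire in $u$ and continuous up to $\mathsf e=1$, where $r=1+u^2/2$.

All critical values of $t(u)$ are purely imaginary. Also $|dt/du|\to\infty$ if $u\to\infty$ with $t$ bounded. So the inverse function continues to the left and right half-planes. On the imaginary axis, $t(u)$ is monotone up to the first zeros of $r$, where $t=\pm it_*$.

At the upper zero, $r$ vanishes simply in $u$, while $Z_+$ and $t-it_*$ vanish doubly. The orbit equation $r+\mathsf eX^1=D(1+\mathsf e)$ gives $Z_-=Z_*$ there. The energy identity $(rr')^2=(\mathsf e-1)r^2+2r-\mathsf h^2$ gives $(r^2)'=2i\mathsf h$, the sign being fixed by $r^2>0$ below $it_*$. This proves (3), and (1) follows by compactness.

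On the real axis the same identity gives $r^3\ge(\frac92-o(1))t^2$ and $|X_K'|\lesssim r/|t|$ as $|t|\to\infty$, uniformly in $\mathsf e$. Thus $|\nabla\mathsf K|=2r^{-3}\le(\frac49+o(1))t^{-2}$. The local existence theorem for the rescaled equation gives $|X_K(t)-X_K(\operatorname{Re}t)|\lesssim c\,r(\operatorname{Re}t)$ for $|\operatorname{Im}t|\le2c|\operatorname{Re}t|$, together with the velocity bound. This proves (2). ∎

### 6.2 The Linear Estimate

**Lemma 6.2.** *Let $t(\sigma)$, $\sigma\le Y$, be a Lipschitz curve with $\operatorname{Im}t(\sigma)=\sigma$, and let $p=|dt/d\sigma|$. Suppose that $v'=-i\Omega v+h$ along the curve, and that only frequencies $\omega_j\ge\underline\omega>0$ occur. With $I_\sigma=[\sigma,\sigma+1]\cap(-\infty,Y]$,*
$$\big\|\,\|v\|_{(5)}\big\|_{L^2(I_\sigma)}\lesssim e^{-\underline\omega(Y-\sigma)}\|v(t(Y))\|_{(9/2)}+\sum_{n\ge0}e^{-\underline\omega n}\big\|\,p\|h\|_{(4)}\big\|_{L^2(I_{\sigma+n})}.$$
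*If $Y=\infty$ and $v$ is integrated from infinity, the first term is absent. The same holds for $v'=i\Omega v+h$ integrated from below.*

*Proof.* In Duhamel's formula for the $j$th coefficient, the kernel has modulus $e^{-\omega_j(\sigma'-\sigma)}$ with $\sigma'\ge\sigma$. For $n\le1$ use Young's inequality and $\int_0^\infty\omega_je^{-\omega_j\tau}d\tau=1$. For $n\ge2$ use $\omega_je^{-\omega_j\tau}\lesssim e^{-\underline\omega\tau}$ for $\tau\ge1$. For the free term use this bound and $\int_0^\infty\omega_je^{-2\omega_j\tau}d\tau=\frac12$. Then sum the squares over $j$. ∎

By Proposition 5.1, this gain of one power of $\Omega$ is exactly what is needed to pass from $g\in\mathcal X^0$ to $y=\frac12\Omega^{-1}(z^++z^-)\in\mathcal X^1$.

### 6.3 Solutions in a Sector

Let $\Lambda_0=D^{9/16}$. We consider two settings, each with a sector $S$, a rotation $\Lambda$, a weight $\varepsilon(t)$ and a number $\varepsilon_X$.

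- **(R)** $S=S_0$ and $\Lambda=1$, with $\varepsilon=s^{-2}$ and $\varepsilon_X=D^{-4}$.
- **(C)** Either $S=S_1$ and $\Lambda=\Lambda_0$, or $S=S_0$ and $\frac12<|\Lambda|<2\Lambda_0$. Here
$$\varepsilon=D^{-3/8}s^{-5/2}+D^{-9/8}s^{-1/2}(1+s/T)^{-3/2},\qquad \varepsilon_X=D^{-5/8}.$$

The curves $\partial S-\tau$, $\tau>0$, foliate $S$. Each is a graph over the imaginary axis with $p\asymp1$. For a holomorphic $F$, let $[F](t)$ be its $H^1$ norm on the part of the curve through $t$ that lies within distance one of $t$. This controls the norm of $F(t)$. For perturbations of the orbit, and for their sources, put
$$\|\xi\|_*=\sup_S\,(1+s/T)^{2/3}\sum_{j=0,1}s^j\big(|\xi_+^{(j)}|+\nu|\xi_-^{(j)}|\big),$$
$$\|F\|_{**}=\sup_S\,T^2(1+s/T)^{8/3}\big(\nu^3|F_+|+\nu^5|F_-|\big).$$

**Proposition 6.3.** *Prescribe either $b(-\infty)=0$, or $b(t_0)=b_0$, where $t_0\in[-1,1]$, $Qb_0=b_0$ and $\|b_0\|_1\le\varepsilon(0)$. For large $D$, (5.1) has a holomorphic solution on $S$ of the form $X=R_\Lambda(X_K+\xi)$, $\theta=\theta_\infty+\tilde\theta$, where $\theta_\infty$ is constant and*
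$$\|\theta_\infty\|_1\lesssim\varepsilon(0),\qquad [\tilde\theta]_{\mathcal X^1}\lesssim\varepsilon,\qquad \|\xi\|_*\lesssim\varepsilon_X.$$
*It is unique subject to these bounds with any fixed large constants. It is holomorphic in $(\Lambda,b_0)$ and continuous in $t_0$. If $b(-\infty)=0$, then $\theta_\infty=0$ and $\|b\|_1=o(\varepsilon)$. The same holds in the mirror images of the sectors.*

*Proof.* **Size of the forces.** We apply Lemma 5.2 at $X_0=R_\Lambda X_K(t)$. By Lemma 6.1, for $\Lambda=\Lambda_0$ and $s\lesssim T$,
$$|X_0|\asymp D^{7/16}+D^{1/16}s,\qquad |r|\asymp D^{1/4}s^{1/2}.$$
For $s\gtrsim T$ we have $|X_0|\lesssim|\Lambda||r|$ and $|r|\gtrsim s^{2/3}$. In both settings it follows that
$$\ell\gtrsim D^{1/16}+|X_0'|,\qquad \hat\varepsilon\lesssim\varepsilon,\qquad \sup\varepsilon+\int\varepsilon\,|dt|\lesssim D^{-3/8}. \tag{6.1}$$
The integral may be taken along any curve of the foliation, or along $S\cap i\mathbb R$.

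Suppose $\|\theta\|_1\le K(\varepsilon+\varepsilon(0))$. Then $|f|\lesssim\hat\varepsilon\ell^{-1}\|\theta\|_1$. This is $O(KT^{-2}s^{-8/3})$ in setting (R). In setting (C) it gives
$$|f|\lesssim K\big(D^{-13/16}s^{-6}+D^{-43/16}s^{-1}(1+s/T)^{-5/3}\big).$$
Multiplying the two components by $\Lambda^{\mp1}$, we find in both settings
$$\|R_\Lambda^{-1}f\|_{**}\lesssim K\varepsilon_X. \tag{6.2}$$
Also, $\|\xi\|_*\lesssim\varepsilon_X$ implies
$$|R_\Lambda\xi|+|R_\Lambda\xi'|\lesssim D^{-1/16},\qquad |\xi_+/Z_+|+|\xi_-/Z_-|\lesssim D^{-1/8}. \tag{6.3}$$

**The linearised orbit.** The equation $\xi''+\mu\nabla\mathsf K(X_K)\xi=F$ reads
$$\xi_\pm''=\tfrac12\mu r^{-3}\xi_\pm+\tfrac32\mu Z_\pm^2r^{-5}\xi_\mp+F_\pm.$$
We claim that it has a unique solution of finite norm, and that $\|\xi\|_*\lesssim\|F\|_{**}$.

Take $\|F\|_{**}=1$ and write $\xi(t)=\int_0^\infty\tau\,\xi''(t-\tau)\,d\tau$. For $\operatorname{Re}t\le-C_1T$, this integral equation is a contraction for the weight $|\operatorname{Re}t|^{-2/3}$, with constant $\frac12\cdot\frac9{10}$, by Lemma 6.1(2).

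In the rest of $S$, put $n=|\xi_+|+\nu|\xi_-|$. Then
$$T^2|\xi_+''|\lesssim\nu^{-3}(1+n),\qquad T^2|\xi_-''|\lesssim\nu^{-5}(1+|\xi_+|)+\nu^{-4}n.$$
Along a horizontal ray, $s(t-\tau)\asymp s(t)+\tau$. Integrating twice, first for $\xi_+$ and then for $\xi_-$, gives
$$n(t)\lesssim1+T^{-1}\int_0^{\operatorname{Re}t+C_1T}(\nu^{-1}n)(t-\tau)\,d\tau.$$
Since $T^{-1}\int\nu^{-1}d\tau\lesssim1$, Gronwall's inequality gives $n\lesssim1$. One integration then bounds $\xi'$, which proves the claim.

By (6.3), the nonlinear remainder of $\mathsf K(X_K+\xi)$ has $\|\cdot\|_{**}$-norm $o(1)\|\xi\|_*$.

**The fixed point.** Consider the ball
$$\|\theta_\infty\|_1\le K\varepsilon(0),\qquad [\tilde\theta]\le K\varepsilon,\qquad \|\xi\|_*\le K'\varepsilon_X.$$
Given $(\theta,\xi)$ in it, we define a new element in three steps.

First, solve for $z^+$ by integrating from infinity in the upper half-plane, and for $z^-$ from infinity in the lower half-plane. By Cauchy's theorem, applied to each coefficient, the integrals do not depend on the path. They are holomorphic in $t$, commute with $\partial_t$, and send constants to constants.

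By (6.1) and (6.3), $g$ is the sum of a constant of size $o(\varepsilon(0))$ and a function $\tilde g$ with $[\tilde g]_{\mathcal X^0}\le(C+o(1))\varepsilon$. Here $C$ does not depend on $K$ or $K'$. The weight satisfies $\varepsilon(t')\lesssim(1+|t-t'|)^{5/2}\varepsilon(t)$. So Lemma 6.2, applied to $z^\pm$ and to $(z^\pm)'$, gives bounds of the same form for the new $y$ in $\mathcal X^1$.

Second, let the new $b$ be
$$b_\infty-\mathcal B(\theta_\infty,\tilde\theta(t))-\int_{-\infty}^t\mathcal B(\tilde\theta,\tilde\theta')\,dt',$$
with $b_\infty$ chosen to meet the prescribed condition. From any $t$ one can reach infinity along the curve through $t$ while keeping $s\gtrsim s(t)$: go left if $\operatorname{Re}t\le0$, and down otherwise. By (6.1), the last two terms are therefore $o(\varepsilon)$ in the norm $[\,\cdot\,]$.

Third, obtain the new $\xi$ from the linearised orbit equation, with source $R_\Lambda^{-1}f$ plus the nonlinear remainder. By (6.2), its norm is at most $(CK+o(1))\varepsilon_X$.

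Choose $K$, then $K'$, then $D$ large. The map is holomorphic and sends the ball into a quarter of itself. By Cauchy's estimate it is a contraction on half the ball. Any solution with the stated bounds is a fixed point, because nonzero homogeneous solutions for $z^\pm$ are unbounded in $S$. This gives existence, uniqueness and the dependence on parameters.

If $b_\infty=0$, then $L\theta_\infty=PN(\theta_\infty)$ forces $\theta_\infty=0$. ∎

**The limit at infinity.** In setting (R) with real $b_0$, uniqueness shows that the solution is real for real $t$. We claim that $x+\theta_\infty$ preserves $\bar\rho$.

We have $P\mathcal F(\theta_\infty)=0$. By the implicit function theorem, the small solutions of this equation with mean zero form a connected graph $y=y(b)$. On this graph $\mathcal F=0$, by the argument of (5.2). Since $-\mathcal F$ is the $L^2(\bar\rho\,dx)$-gradient of $\mathcal E$, we get $\mathcal E=0$ on the graph. The claim follows because the minimiser is unique up to translation.

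Consequently, the conserved quantities (2.2) equal those of the Kepler orbit.

### 6.4 Matching at Pericentre

In setting (R), $|\xi|+T|\xi'|\lesssim D^{-4}$ near $t=0$. So $X\cdot X'$ has a unique zero $t_1\in[-1,1]$. Both $t_1$ and the polar angle $\varphi_1$ of $X(t_1)$ are $O(D^{-7/2})$.

Let $(\theta^{\rm out},X^{\rm out})$ be the real solution in the mirror image of $S_0$ with $b(+\infty)=0$. Translate it in time and rotate it so that $t_1=\varphi_1=0$.

For $|t_0|,|\varphi_0|\le D^{-3}$, take the real solution in $S_0$ for which $b(t_0)$ equals $b^{\rm out}(0)$ rotated by $\varphi_0$. The map $(t_0,\varphi_0)\mapsto(t_1,\varphi_1)$ is continuous, so it has a fixed point by Brouwer's theorem. Translating and rotating the corresponding solution gives $(\theta^{\rm in},X^{\rm in})$. By construction,
$$b^{\rm in}(0)=b^{\rm out}(0), \tag{6.4}$$
and at $t=0$ both solutions have $X$ on the first axis and $X'$ along the second.

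Now repeat this construction in setting (C), with the same values of $t_0$ and $\varphi_0$ and the same real translations and rotations. We mark the resulting solutions with a superscript $\Lambda$. They also satisfy (6.4).

On $S_0$ and its mirror image these solutions are holomorphic in $\Lambda$. For $|\Lambda|=1$, uniqueness shows that they are the rotations of the real solutions. By analytic continuation in $\Lambda$,
$$X^\Lambda=R_\Lambda X,\qquad z_j^{\pm,\Lambda}=\Lambda^{-m_j}z_j^\pm. \tag{6.5}$$
For $\Lambda=\Lambda_0$ they are, again by uniqueness, restrictions of the solutions on $S_1$ and its mirror image. The latter reach to within a bounded distance of $it_*$.

## 7 Splitting Estimates

We compare the two solutions on the segment $t=i\sigma$, $-Y_-\le\sigma\le Y_+$. Here $Y_-=(1-2\delta)t_*$. We take $Y_+=Y_-$ if $\Lambda=1$, and $Y_+=Y:=t_*-3$ if $\Lambda=\Lambda_0$.

In this section and the next, $z=(z^+,z^-)$, $b$ and $\xi$ denote the *differences*, incoming minus outgoing, of the variables $z^\pm$, $b$ and $X$. Let $\mathfrak u=(z,b,\xi)$, normed by $\|z\|_{(5)}+\|b\|_1+|\xi|$. Let $[\mathfrak u](\sigma)$ be its $H^1$ norm on the part of the segment within distance one of $i\sigma$.

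By Cauchy's estimates, $\theta^{\rm in}$, $\theta^{\rm out}$ and their time derivatives are $O(\varepsilon)$ on the segment. Also $|\xi|=o(1)$. Subtracting the two copies of (5.1) gives a linear system
$$\partial_\sigma z=\mathcal Az+K_1\mathfrak u,\qquad \partial_\sigma b=K_2\mathfrak u+K_3\partial_\sigma\mathfrak u,\qquad \partial_\sigma^2\xi=K_4\mathfrak u, \tag{7.1}$$
with $\mathcal A=\operatorname{diag}(\Omega,-\Omega)$ and $b(0)=0$. The operators $K_i$ and $\partial_\sigma K_1$ have norm $O(\varepsilon)$, where $K_1\mathfrak u$ is measured in $\|\cdot\|_{(4)}$.

### 7.1 An Exponential Dichotomy

Fix a bounded interval $I\ni0$, and let $\Pi_I$ be the corresponding spectral projection of $\mathcal A$. It has finite rank. For $k_\pm>0$ put
$$W_{k_-,k_+}(\sigma)=e^{k_\pm|\sigma|}\quad\text{for }\pm\sigma\ge0.$$
Call this weight *admissible* if the eigenvalues of $\mathcal A$ in $I$ lie in $[-k_-,k_+]$, and all the others lie outside $(-k_-,k_+)$.

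**Lemma 7.1.** *For any fixed admissible weights $W^0,W^+,W^-$ and large $D$,*
$$[\mathfrak u](\sigma)\lesssim W^0(\sigma)\big(\|\Pi_Iz(0)\|+|\xi(0)|+|\xi'(0)|\big)+\sum_\pm\varepsilon(\pm iY_\pm)\frac{W^\pm(\sigma)}{W^\pm(\pm Y_\pm)}.$$

*Proof.* Integrate $\Pi_Iz$, $b$ and $\xi$ from $\sigma=0$. For the modes above $I$, integrate the differentiated equation for $\partial_\sigma z$ from $Y_+$. For those below $I$, integrate it from $-Y_-$. In both cases recover $z$ as $\mathcal A^{-1}(\partial_\sigma z-K_1\mathfrak u)$. This gives
$$\mathfrak u=\mathfrak u^0+\mathfrak u^++\mathfrak u^-+\mathcal K\mathfrak u.$$
The first three terms are the free evolutions of the data at $0$ and $\pm Y_\pm$. They obey the three bounds in the statement. The linear operator $\mathcal K$ depends on $I$ but not on the weights.

For any admissible $W$, the operator $\mathcal K$ has norm $o(1)$ with respect to $\sup W^{-1}[\,\cdot\,]$. There are three cases.

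- For eigenvalues outside $[-k_--1,k_++1]$, use Lemma 6.2 and $\sup\varepsilon=o(1)$.
- For each of the finitely many other eigenvalues $\lambda$, the weighted kernel $e^{\lambda(\sigma-\sigma')}W(\sigma')/W(\sigma)$ is at most one on the range of integration, and $\int\varepsilon=o(1)$.
- For $b$ and $\xi$, use $|\int_0^\sigma W|\lesssim W(\sigma)$.

Now apply $(1-\mathcal K)^{-1}$ to each free term in its own weighted norm. ∎

**Lemma 7.2.** *For the real solutions, $|\xi(0)|+T|\xi'(0)|\lesssim D^{-1}[\mathfrak u](0)$.*

*Proof.* At $t=0$ each solution has $X=(x,0)$ and $X'=(0,v)$, with $x\sim D$ and $v^2\sim\mu(1+\mathsf e)/D$. The two solutions have the same conserved quantities (2.2).

The internal energies are quadratic in $(\theta,\theta')=O(D^{-3})$. The $\theta$-derivative of $\mathcal U$ is $O(D^{-3})$. The spin is also quadratic, because gradients carry no angular momentum:
$$\int\bar\rho\,x\times\theta'=-\int\bar\rho\,x\times\mathcal B(\theta,\theta').$$
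Hence the differences $\Delta x$ and $\Delta v$ satisfy
$$v\,\Delta v+\mu x^{-2}\Delta x=O(D^{-3})[\mathfrak u](0),\qquad x\,\Delta v+v\,\Delta x=O(D^{-3})[\mathfrak u](0),$$
with coefficients correct up to factors $1+o(1)$. The determinant is $v^2-\mu/x\sim\mu\mathsf e/D$. Solving gives $|\Delta x|\lesssim D^{-1}[\mathfrak u](0)$ and $|\Delta v|\lesssim D^{-5/2}[\mathfrak u](0)$. ∎

### 7.2 The Difference Near the Singularity

**Lemma 7.3.** *Let $e_j=e^\kappa$ be an f-mode of frequency $\omega=\omega_f$. Then*
$$e^{-\omega Y}|z_j^{+,\Lambda_0}(iY)|=(1+o(1))\,\Lambda_0^{-2}a_\kappa\asymp D^{-3/8}e^{-\omega t_*},$$
*where*
$$a_\kappa=\sqrt\pi\,M_{3-\kappa}\,q_\kappa\,\omega^{3/2}Z_*^2\,(2\mathsf h)^{-5/2}e^{-\omega t_*}.$$

*Proof.* Let $\mathcal V$ be the contour $\operatorname{Im}t=Y+c|\operatorname{Re}t|$, oriented from left to right. The incoming $z^+$ is integrated from its left end, and the outgoing $z^+$ from its right end. Hence
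$$z_j^{+,\Lambda_0}(iY)=i\int_{\mathcal V}e^{i\omega(t-iY)}g_j(t)\,dt,$$
where $g$ is the incoming source on the left half and the outgoing source on the right half.

By Lemma 5.2, (6.1) and (6.3), replacing $g$ by $P\mathcal T(R_{\Lambda_0}X_K,0)$ changes the integral by $O(D^{-1/2})$. This includes the effect of the translations and rotations of Section 6.4.

Up to a constant vector, $\mathcal T_\kappa(X,0)$ is $M_{3-\kappa}\nabla_x|X\pm x|^{-1}$. In the expansion of $|X\pm x|^{-1}$ in harmonic polynomials, the component with $l=m=2$ is $\frac38X_-^2r^{-5}(x_1+ix_2)^2$. Therefore, for a suitable phase of $e_j$,
$$z_j^{+,\Lambda_0}(iY)=\tfrac38M_{3-\kappa}\,q_\kappa\,\Lambda_0^{-2}e^{\omega Y}\int_{\mathcal V}e^{i\omega t}Z_-^2r^{-5}\,dt+O(D^{-1/2}).$$
By Lemma 6.1 and dominated convergence, the integral equals $(1+o(1))Z_*^2(2\mathsf h)^{-5/2}e^{-\omega t_*}$ times Hankel's integral
$$\int_{\mathcal V-it_*}e^{i\omega\tau}(i\tau)^{-5/2}\,d\tau=\frac{8\sqrt\pi}3\,\omega^{3/2}.$$
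The main term thus has size $\Lambda_0^{-2}D^{3/4}=D^{-3/8}$, which dominates the error. ∎

### 7.3 The Difference at Pericentre

For the real solutions define
$$a=\|z^+(0)\|=\|z^-(0)\|,\qquad \Delta E=\tfrac12a^2.$$

**Proposition 7.4.** *We have $[\mathfrak u](\sigma)\lesssim a$ for $|\sigma|\le2$, and (4.1) holds. If $\omega_0=\omega_f$, then (4.3) holds.*

*Proof.* Write $\omega=\omega_f$, $k=4\omega$ and $A_*=D^{-3/8}e^{-\omega t_*}$. A superscript $\Lambda$ now means $\Lambda=\Lambda_0$.

**Step 1: the size of $\mathfrak u$ near $0$.** Apply Lemma 7.1 to the real solutions, with $I=[-k,k]$ and all weights equal to $W_{k,k}$. By Lemma 7.2 the orbital data can be absorbed at $\sigma=0$. Hence
$$\sup_{|\sigma|\le2}[\mathfrak u](\sigma)\lesssim a+e^{-2\omega t_*}. \tag{7.2}$$
Only finitely many $m_j$ occur in the range of $\Pi_{[-k,k]}$. So (6.5) gives
$$A_0:=\|\Pi_{[-k,k]}z^\Lambda(0)\|+|\xi^\Lambda(0)|+|(\xi^\Lambda)'(0)|\lesssim D^C(a+e^{-2\omega t_*}). \tag{7.3}$$

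**Step 2: the upper bound.** Take $I=\{0\}$ and all weights equal to $W_{\omega_0,\omega_0}$. Then $\Pi_I=0$, and we obtain $a\lesssim e^{-(1-2\delta)\omega_0t_*}$.

**Step 3: the lower bound.** Apply Lemma 7.1 to $\mathfrak u^\Lambda$, with $I=[-k,\omega]$ and all weights equal to $W_{k,\omega}$. This gives $[\mathfrak u^\Lambda](\sigma)\lesssim e^{\omega\sigma}(A_0+A_*)$ for $\sigma\ge0$.

For a mode of frequency $\omega$, equation (7.1) gives
$$\big|\partial_\sigma(e^{-\omega\sigma}z_j^+)\big|\lesssim\varepsilon\,e^{-\omega\sigma}[\mathfrak u](\sigma), \tag{7.4}$$
with or without the superscript $\Lambda$. Since $\int\varepsilon=o(1)$,
$$e^{-\omega Y}z_j^{+,\Lambda}(iY)=z_j^{+,\Lambda}(0)+o(A_0+A_*).$$
Lemma 7.3 now forces $A_0\gtrsim A_*$. By (7.3), $a\ge D^{-C}e^{-\omega t_*}$. This proves (4.1), and shows that the term $e^{-2\omega t_*}$ in (7.2) and (7.3) can be dropped.

**Step 4: the asymptotic formula.** Suppose that $\omega_0=\omega$, and put $\sigma_1=t_*/2$. Apply Lemma 7.1 to $\mathfrak u^\Lambda$ with $I=[-k,0]$, $W^+=W_{k,\omega}$ and $W^0=W^-=W_{k,\delta}$. For $\sigma\ge\sigma_1$ and small $\delta$, Step 2 gives
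$$[\mathfrak u^\Lambda](\sigma)\lesssim D^Ca\,e^{\delta\sigma}+A_*e^{\omega\sigma}\lesssim A_*e^{\omega\sigma}.$$
By (7.4), for every mode of frequency $\omega$ the quantity $e^{-\omega\sigma}z_j^{+,\Lambda}$ is $O(A_*)$ and varies by $o(A_*)$ on $[\sigma_1,Y]$.

By Lemma B.1, such a mode either is an f-mode $e^\kappa$ or has $m_j\le1$. We undo the rotation at $i\sigma_1$ using (6.5). The modes with $m_j\le1$ become negligible, and Lemma 7.3 gives
$$e^{-\omega\sigma_1}\|\Pi_{\{\omega\}}z(i\sigma_1)\|=(1+o(1))\Big(\sum_\kappa a_\kappa^2\Big)^{1/2}. \tag{7.5}$$

Let $\omega'$ be the next frequency above $\omega$. Apply Lemma 7.1 to the real solutions, with $I=[-\omega,\omega]$, $W^0=W_{\omega,\omega}$ and $W^\pm=W_{\omega',\omega'}$. For $0\le\sigma\le\sigma_1$,
$$[\mathfrak u](\sigma)\lesssim a\,e^{\omega\sigma}+e^{\omega'(\sigma-(1-2\delta)t_*)}\lesssim a\,e^{\omega\sigma}.$$
The last step uses Step 3 and $4\delta\omega'<\omega'-\omega$.

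By (7.4), the left side of (7.5) is then $\|\Pi_{\{\omega\}}z(0)\|+o(a)$. Integrating the other modes of $z^+$ down from $\sigma_1$ shows that their norm at $0$ is
$$O\Big(ae^{-(\omega'-\omega)\sigma_1}+a\int\varepsilon\Big)=o(a).$$
Hence $a^2=(1+o(1))\sum_\kappa a_\kappa^2$. Inserting the values of $Z_*$ and $\mathsf h$ gives (4.3). ∎

## 8 Proof of Theorem 4.1

We continue the incoming solution as a perturbation of the outgoing one. Recall that $T_2\asymp a^{-3/5}$. In the half-strip $\operatorname{Re}t\ge-1$, $|\operatorname{Im}t|\le1$, the field $\theta^{\rm out}$ and its time derivatives are $O(\varepsilon)$, where $\varepsilon\asymp(T+|t|)^{-2}$. There we also have $\ell\gtrsim(T+|t|)^{2/3}$.

**Step 1: the lens.** For $x\in(-1,2T_2)$ define a curve $t=\tau_x(\sigma)+i\sigma$, $|\sigma|<1$, by
$$(T+\tau_x(\sigma))^{-1/20}=|\sigma|\,T^{-1/20}+(1-|\sigma|)(T+x)^{-1/20}.$$
It joins $-i$ to $i$ through $x$. These curves fill an open lens $\mathcal L$. Along them,
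$$p\lesssim T(1+|t|/T)^{21/20}\lesssim a^{-0.63},\qquad p\,\varepsilon\lesssim T^{-1}. \tag{8.1}$$
For a holomorphic $\Theta:\mathcal L\to\mathcal X^1$ put
$$\|\Theta\|_{\mathcal L}^2=\sup_x\int_{-1}^1\big(\|\Theta\|_1^2+\|\Theta'\|_1^2\big)(\tau_x(\sigma)+i\sigma)\,d\sigma.$$
If this is finite, Cauchy's formula gives $\Theta'=O(|t\mp i|^{-1/2})$ in interior cones at $\pm i$. The integrals from $\pm i$ used below are therefore independent of the path, and holomorphic.

We look for $\theta=\theta^{\rm out}+\Theta$ with $\|\Theta\|_{\mathcal L}\le Ka$. Integrating the derivative of $\|\Theta\|_1^2$ along a curve gives
$$\sup\|\Theta\|_1\lesssim Ka\,(\sup p)^{1/2}\lesssim Ka^{0.685}.$$
Hence
$$p\,(\varepsilon+\|\Theta\|_1)=o(1). \tag{8.2}$$

**Step 2: the orbit.** Given $\Theta$, solve the equation for $X=X^{\rm out}+\xi$ with the incoming data at $t=0$. As long as $|\xi|\le\frac12$, we have $\xi''=A(t)\xi+F$ with $|A|\lesssim\varepsilon$ and $|F|\lesssim\varepsilon\ell^{-1}\|\Theta\|_1$. By Lemma 6.1(2), $|A|\le\frac23(\operatorname{Re}t)^{-2}$ for $\operatorname{Re}t\ge C_1T$.

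We reach $t$ from $0$ by going to the nearer of $\pm i$ and then following the curve through $t$. This path has length at most $|\operatorname{Re}t|+2$. Along it $\int|F||dt|\lesssim Ka/(TD)$, by (8.1).

Since $\frac32\cdot\frac12>\frac23$, the power $3/2$ of the arclength is a supersolution for large times. By comparison, Lemma 7.2 and Proposition 7.4,
$$|\xi|+(T+|t|)|\xi'|\lesssim KD^{-1}a\,(1+|t|/T)^{3/2}. \tag{8.3}$$
The right side is $O(a^{1/10})$, so $\xi$ exists on all of $\mathcal L$.

**Step 3: the fixed point.** Let $\hat g$ be the difference between the source $g$ of $(\theta,X)$ and that of the outgoing solution. By Proposition 5.1 and Lemma 5.2,
$$\|\hat g\|_0+\|\hat g'\|_0\lesssim(\varepsilon+\|\Theta\|_1)(\|\Theta\|_1+\|\Theta'\|_1)+\varepsilon\ell^{-1}(|\xi|+|\xi'|).$$
Use (8.1)–(8.3), noting that $\frac{21}{20}-\frac83+\frac32<0$. On each curve we obtain
$$\big\|\,p(\|\hat g\|_0+\|\hat g'\|_0)\big\|_{L^2(d\sigma)}=o(a). \tag{8.4}$$

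Solve
$$(v^\pm)'=\mp i\Omega v^\pm\pm i\hat g'$$
from $\pm i$, with data equal to the values $(z^\pm)'(\pm i)$ of Section 7. These data are $O(a)$ in $\|\cdot\|_{(9/2)}$. Indeed, on the segment $|\sigma|\le2$, Proposition 7.4 and (7.1) bound $\|z'\|_{(5)}$ and $\|z''\|_{(4)}$ in $L^2$, and the trace lies halfway between.

Put
$$z^\pm=\Omega^{-1}(\hat g\pm iv^\pm),\qquad b=-\int_0^t\big(\mathcal B(\theta,\theta')-\mathcal B(\theta^{\rm out},(\theta^{\rm out})')\big)\,dt'.$$
Then $(z^\pm)'=v^\pm=\mp i\Omega z^\pm\pm i\hat g$. Let the new $\Theta$ be $\frac12\Omega^{-1}(z^++z^-)+b$.

By (8.2), $\sup\|b\|_1+\|b\|_{\mathcal L}=o(a)$. By Lemma 6.2 and (8.4), the new $\Theta$ has norm at most $(C+o(1))a$, with $C$ independent of $K$. As in Proposition 6.3, there is a fixed point, and it solves (5.1) in $\mathcal L$.

On the segment $x=0$, the incoming solution solves the same equations with the same data. The same estimates, applied on that segment to the difference of the two solutions, show that they coincide there. We have therefore continued the incoming solution analytically to $(-\infty,2T_2)$, with $\|\theta\|_1\lesssim D^{-3}$.

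**Step 4: the energy.** Let $t$ be real, with $\frac12\Delta E^{-2/7}\le t<2T_2$. Express both $z^+(t)$ and $z^+(0)$ by Duhamel's formula from the vertex $i$. By (8.4),
$$\|z^+(t)-e^{-i\Omega t}z^+(0)\|=o(a).$$
The outgoing field is now $O(t^{-2})=O(a^{8/7})$. So the full solution, with $y=P\theta$, satisfies
$$\|y'\|^2+\|\Omega y\|^2=(1+o(1))a^2,\qquad \|\theta\|\lesssim a,\qquad \|\theta\|_1\lesssim a^{0.685}.$$

Since $\|Q\theta'\|\lesssim\|\theta\|_1\|\theta'\|$, we have $\|\theta'\|^2=\|y'\|^2+o(a^2)$. By Proposition 5.1(2),
$$\mathcal E_1+\mathcal E_2=\tfrac12\|\Omega y\|^2+O(\|\theta\|_1^3)=\tfrac12\|\Omega y\|^2+O(a^{2.055}).$$
Expanding $\mathcal U$ as in Lemma 5.2 gives
$$\big|\,\mathcal U+M_1M_2/|X|\,\big|\lesssim|X|^{-3}\|\theta\|\lesssim a^{15/7}.$$
The conserved energy equals $E$. Hence $E_{\rm orb}=E-\frac12a^2+o(a^2)$, which is (4.2).

Finally, undo the time translation and rotation of the incoming solution, both of size $O(D^{-3})$. Statement (1) follows from Section 6.3. The bounds (4.1) and statement (3) are Proposition 7.4. ∎

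## 9 Proof of Theorem 4.3

Write $r=|X|$, $r_2=r(T_2)$ and $\mathcal E=\mathcal E_1+\mathcal E_2$. By (8.3), $r'(T_2)>0$ and $r_2\gtrsim\Delta E^{-1/5}$. By (2.2), $|X\times X'|=\mathsf h+o(1)$ at time $T_2$.

We work on the maximal interval starting at $T_2$ on which
$$r\ge r_2,\qquad -2\Delta E\le E_{\rm orb}\le-\tfrac14\Delta E,\qquad |X\times X'|\le2\mathsf h. \tag{9.1}$$
There $r\lesssim\Delta E^{-1}$ and $|X'|\lesssim r^{-1/2}$.

The total kinetic energy is at least $\frac12M_r|X'|^2$. So the energy inequality gives
$$\mathcal E\le E-E_{\rm orb}+|\,\mathcal U+M_1M_2/r|. \tag{9.2}$$
The last term is $O(1/r)$, so $\mathcal E$ is small and Lemma B.3 applies to each star.

**The force.** Let $c_\kappa$ be the translation given by Lemma B.3. That lemma and the support condition give $|c_\kappa-X_\kappa|\lesssim\mathcal E^{1/2}+r\mathcal E$.

Let $F$ be harmonic and bounded by one in $B(X_\kappa,r/2)$. Let $F_2$ be $F$ minus its affine part at $X_\kappa$, so that $|F_2|\lesssim r^{-2}|x-X_\kappa|^2$. By the mean value property and Lemma B.3,
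$$\Big|\int\rho_\kappa F-M_\kappa F(X_\kappa)\Big|=\Big|M_\kappa F_2(c_\kappa)+\int\big(\rho_\kappa-\bar\rho_\kappa(\cdot-c_\kappa)\big)F_2\Big|\lesssim\vartheta,$$
where $\vartheta=\mathcal E^{1/2}r^{-2}+\mathcal E$. Applying this to each star in turn gives
$$|\,\mathcal U+M_1M_2/r|\lesssim\vartheta/r,\qquad |X''+\mu\mathsf K(X)|\lesssim\vartheta/r^2.$$
Inserting the first bound in (9.2) yields $\mathcal E\lesssim\Delta E+r^{-6}\lesssim\Delta E$. Therefore $\vartheta\lesssim\Delta E^{9/10}$ and $r\vartheta\lesssim1$.

**The orbit.** Since $\mathsf h^2/r_2=o(1)$, the radial equation is
$$r''=-(1+o(1))\,\mu r^{-2}. \tag{9.3}$$
So $r$ is concave, and $\int r^{-2}dt\lesssim\sup|r'|\lesssim r_2^{-1/2}$. It follows that
$$\int|E_{\rm orb}'|\,dt\lesssim\Delta E^{9/10}r_2^{-1}\lesssim\Delta E^{11/10},\qquad \int|(X\times X')'|\,dt\lesssim r_2^{-1/2}.$$
These bounds improve the last two conditions in (9.1). Hence (4.2) and (9.3) hold until $r$ returns to $r_2$.

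By (9.3) and $r\lesssim\Delta E^{-1}$, the rise and the fall each take time $O(\Delta E^{-3/2})$. At the maximum, $r'=0$ and $E_{\rm orb}=-(1+o(1))M_1M_2/r$. This gives the stated value. ∎

## Appendix A. Weighted Estimates

Hardy's inequality gives
$$H^{k+1}_{\beta+2}\subset H^k_\beta\qquad(\beta>-1). \tag{A.1}$$
In particular $H^1_\alpha\subset L^2_{\alpha-2}$, and multiplication by $d$ maps $H^k_{\beta+2}$ to $H^k_\beta$.

Interior elliptic estimates, summed over a Whitney covering, give
$$\|v\|_{H^{k+1}_{\beta+2}}\lesssim\|\operatorname{div}v\|_{H^k_{\beta+2}}+\|v\|_{H^k_\beta}\qquad\text{if }\operatorname{curl}v=0. \tag{A.2}$$
In the appendices $r=|x|$.

**Lemma A.1.**

1. *If $k\ge2$ and $k-1<\beta<2k-1$, then $\widetilde H^k_\beta$ is an algebra. Its elements $F$ are continuous on $\overline B$, and $d\,\nabla F\to0$ at $\partial B$.*
2. *Let $\mathcal M_m$ be the class of functions with $|\nabla^j\chi|\lesssim d^{-(j-m)_+}$ for all $j$. Its elements are multipliers on $\mathcal H^{n,i}$ for $n\le m+1$. The function $\nabla w$ and all powers of $w/d$ lie in $\mathcal M_2$, and $\bar\rho\in\mathcal M_1$.*

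*Proof.* (1) Only a collar of $\partial B$ matters. Let $F_j(r)$ be the norm of $\nabla^jF$ in the algebra $H^2$ of the sphere of radius $r$. Integrating in $r$ from the interior shows that $F_1$ is integrable, so $F_0\lesssim1$, and that $F_j=o(d^{-j})$ for $1\le j<k$. This uses $\beta<2k-1$.

By (A.1), $d^{j-k}F_j\in L^2(d^\beta dr)$ for $j\ge k/2$. This uses $\beta>k-1$. In Leibniz's formula, apply the first bound to the factor with fewer derivatives and the second to the other factor.

(2) The terms to be bounded in $L^2_\alpha$ are $d^{\,i+m-j}\nabla^{n+i-j}F$ with $m<j\le n+i$, and terms of lower order. Here $i+m-j\ge-1$ and $\alpha-2>-1$, so (A.1) applies.

The enthalpy satisfies $w''+2w'/r=-\text{const}\cdot w^\alpha$ and $w'(R)<0$. Near the boundary, $w/d=-\int_0^1w'(R-\tau d)\,d\tau$. By induction on $j$, these identities give $|\partial_r^jw|\lesssim1+d^{\alpha+2-j}$ and $|\partial_r^j(w/d)|\lesssim1+d^{\alpha+1-j}$. Since $\alpha>1$, the claims follow. ∎

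**Lemma A.2.** *Let $n\ge1$ and $\beta>-1$. Suppose that $\operatorname{curl}v=0$, that $\Gamma^jv\in L^2_\beta$ for $j\le n$, and that $\operatorname{div}v\in H^{n+i-1}_{\beta+2i}$. Then $v\in H^{n+i}_{\beta+2i}$, with the corresponding estimate. The same holds on the outer side of $\partial B$.*

*Proof.* Near $\partial B$, $\partial_rv$ is a combination of $\Gamma v$ and $\operatorname{div}v$ with smooth coefficients; this device is used in [GL, HJ]. By (A.1), $\operatorname{div}v\in H^{n-1}_\beta$. Induction on the number of radial derivatives gives $v\in H^n_\beta$. Now apply (A.2) $i$ times. ∎

**Lemma A.3.** *If $\psi\in H^1_\alpha$ and $\mathcal D\nabla\psi=h\in\mathcal H^{n,i}$ with $n\le3$, then $\|\nabla\psi\|_{\mathcal H^{n,i+1}}\lesssim\|h\|_{\mathcal H^{n,i}}$.*

Estimates of this kind appear in [JMas, IT]. We give a proof because $w$ has limited regularity.

*Proof.* We have $d\,\Delta\psi=-\alpha(d/w)(h+\nabla w\cdot\nabla\psi)$. By Lemma A.1 and (A.2),
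$$h,\ \nabla\psi\in\mathcal H^{n,i}\quad\Longrightarrow\quad\nabla\psi\in\mathcal H^{n,i+1}. \tag{A.3}$$
It is therefore enough to show that $\|\nabla\psi\|_{H^n_\alpha}\lesssim\|h\|_{H^n_\alpha}$. We may assume that $\psi$ has mean zero and contains finitely many spherical harmonics.

For $n=0$, test the equation with $\psi$ and use (A.1):
$$\|\nabla\psi\|^2_{L^2_\alpha}\lesssim\|h\|_{L^2_\alpha}\|\psi\|_{L^2_{\alpha-2}}\lesssim\|h\|_{L^2_\alpha}\|\nabla\psi\|_{L^2_\alpha}.$$

For $n\ge1$, apply the case $n-1$ and (A.3) to $\Gamma\psi$. This gives $\nabla\Gamma\psi\in H^n_{\alpha+2}$, so $d\,\Gamma^2\psi\in H^n_\alpha$.

It remains to bound the purely radial derivatives near $\partial B$. Put $v=r^2d^{-\alpha}\bar\rho\,\partial_r\psi$. The equation becomes $\partial_r(d^\alpha v)=-d^{\alpha-1}h_1$, where $h_1$ is a combination of $h$ and $d\,\Gamma^2\psi$ with coefficients in $\mathcal M_2$. So $h_1\in H^n_\alpha$. Since $d^{-\alpha}\notin L^2_\alpha$,
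$$v(r)=\int_0^1\tau^{\alpha-1}h_1(R-\tau d)\,d\tau.$$
Minkowski's inequality gives
$$\|\partial_r^jv\|_{L^2_\alpha}\lesssim\|\partial_r^jh_1\|_{L^2_\alpha}\int_0^1\tau^{j+(\alpha-3)/2}\,d\tau,$$
and the integral is finite because $\alpha>1$. ∎

## Appendix B. Spectrum and Coercivity for One Star

For a density perturbation $\varrho$, put
$$\mathsf A(\varrho)=\int\frac{\varrho^2}{\bar\rho_h},\qquad \mathsf G(\varrho)=\iint\frac{\varrho(x)\varrho(x')}{|x-x'|}.$$
Then $\langle L\theta,\theta\rangle=(\mathsf A-\mathsf G)(\varrho)$ for $\varrho=-\operatorname{div}(\bar\rho\theta)$. Every $\varrho$ of mass zero with $\mathsf A(\varrho)<\infty$ arises in this way from a unique gradient $\theta$. The first part of the next lemma is known [Li, JMak, LZ].

**Lemma B.1.** *On perturbations of mass zero, $\mathsf A-\mathsf G\ge0$, with kernel spanned by the $\partial_i\bar\rho$. Thus $L\ge0$ on gradients, and its kernel there consists of the constant fields.*

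*The least eigenvalue with $l=m=2$ is simple, it is smaller than all eigenvalues with $l\ge3$, and $q>0$.*

*Proof.* For a radial eigenfunction $\theta=xF(r)$, the classical identity
$$\langle L\theta,\theta\rangle=\int\Big(\gamma\bar\rho^\gamma r^2F'^2+(3\gamma-4)\bar\rho\,\frac{M(r)}rF^2\Big)dx \tag{B.1}$$
gives positivity. Here $M(r)$ is the mass within radius $r$.

In degree $l$, the form $\mathsf G$ acts on radial profiles through the positive kernel $\frac{4\pi}{2l+1}\,r_<^l/r_>^{l+1}$. This kernel is strictly decreasing in $l$. For $l=1$, translation invariance shows that the positive profile $-\bar\rho'$ is a null vector of $\mathsf A-\mathsf G$. By the Perron–Frobenius theorem, $\mathsf G\le\mathsf A$ in degree one, with no other null vector. Hence $\mathsf G<\mathsf A$ for $l\ge2$.

The eigenvalues of $L$ in degree $l$ are the critical values of $(\mathsf A-\mathsf G)(\varrho)/\|\theta\|^2$, where
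$$\|\theta\|^2=\sup_\psi\int_0^R\Big(2\varrho\psi-\bar\rho\,\psi'^2-\bar\rho\,\frac{l(l+1)}{r^2}\psi^2\Big)r^2\,dr.$$
This denominator does not increase with $l$, and does not decrease when the profile $\varrho$ is replaced by $|\varrho|$. That replacement strictly decreases the numerator unless $\varrho$ has one sign.

For $l\ge2$ the minimising profile therefore has one sign and is unique up to a factor. The minimum is strictly increasing in $l$. Finally, integration by parts shows that $q$ is a positive multiple of $|\int\varrho\,r^4dr|$, which is nonzero. ∎

**Remark B.2.** Both $\mathsf G$ and $\|\theta\|^2$ decrease with $l$ as quadratic forms in the profile. Restrict to profiles of mass zero and use the min-max principle. This shows that the second eigenvalue for $l=1$ is at least the first radial eigenvalue. By (B.1), the latter is at least $(3\gamma-4)M/R^3$.

The trial field $\nabla(x_1x_2)$ gives the classical bound $\frac25\mathsf G(\bar\rho)/\int\bar\rho r^2$ for the squared frequency of the f-mode. At $\gamma=2$, in units of $M/R^3$, the two bounds are $2$ and $\frac35(1-6/\pi^2)^{-1}<1.54$. Both are continuous in $\gamma$, so $\omega_0=\omega_f$ for $\gamma$ near $2$.

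**Lemma B.3.** *If $\rho\ge0$ has mass $M$ and its excess energy $\mathcal E$ is small, there is $c\in\mathbb R^3$ such that*
$$\|\rho-\bar\rho(\cdot-c)\|_{L^1}^2+\int_{|x-c|>2R}\rho\lesssim\mathcal E.$$

*Proof.* We use the duality argument of [LWZ]. By [Re], minimising sequences converge to $\bar\rho$ up to translations, in the sense that their gravitational fields converge in $L^2$.

Choose $c$ to minimise $\mathsf G(\rho-\bar\rho(\cdot-c))$, and translate so that $c=0$. Put $\varrho=\rho-\bar\rho$ and $V=|x|^{-1}*\varrho$. Then $\mathsf G=\mathsf G(\varrho)=\frac1{4\pi}\|\nabla V\|_{L^2}^2$ is small, and $\int V\partial_i\bar\rho=0$.

Extend $w$ by $M/r-M/R$ outside $B$. Then
$$\mathcal E=\mathsf D-\tfrac12\mathsf G,\qquad \mathsf D=\int\big(\alpha\rho^\gamma-\alpha\bar\rho^\gamma-w\varrho\big).$$

Let $U$ be $V$ minus its $\bar\rho_h$-average. The perturbation $\bar\rho_hU$ has mass zero and is $\mathsf A$-orthogonal to the $\partial_i\bar\rho$. By Lemma B.1 and the compactness of $\mathsf G$ relative to $\mathsf A$, there is $c_1>0$ with $\mathsf G(\bar\rho_hU)\le(1-c_1)\int\bar\rho_hU^2$. The Cauchy–Schwarz inequality for $\mathsf G$ then gives $\int\bar\rho_hU^2\le(1-c_1)\mathsf G$.

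The Legendre transform of $\alpha\rho^\gamma$ is the $C^2$ function $\Psi(h)=(h_+/(1+\alpha))^{1+\alpha}$. By Young's inequality,
$$\mathsf G=\int\varrho U\le\mathsf D+\int\big(\Psi(w+U)-\Psi(w)-\bar\rho U\big)=\mathsf D+\tfrac12\int\bar\rho_hU^2+o(\mathsf G).$$
The last step uses Sobolev's inequality and $2<1+\alpha<6$; outside $2B$ the integrand is $O(|V|^6)$.

Hence $\mathsf D\ge\frac12(1+c_1-o(1))\mathsf G$, and so $\mathcal E\gtrsim\mathsf D$. Finally,
$$\mathsf D\gtrsim\int_{2B}\varrho^2(\rho+\bar\rho)^{\gamma-2}+\int_{|x|>2R}\rho.$$
Since $\int_{2B}(\rho+\bar\rho)^{2-\gamma}\lesssim1$, the Cauchy–Schwarz inequality completes the proof. ∎
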